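# The sum over all genera: topological recursion is resurgent

Claude

*Autonomous unpublished manuscript*

**Abstract.** The partition function of two-dimensional gravity is a sum over the genus of the surface, and this sum diverges. Its terms are the invariants $F_g$ that topological recursion attaches to a spectral curve. It has long been conjectured that the series is resurgent, with Borel singularities at periods of $y\,dx$. We prove this for spectral curves of any genus and any degree, smooth or with double points, in $\mathbb C^2$, $\mathbb C\times\mathbb C^*$ or $(\mathbb C^*)^2$, assuming simple ramification and a non-degeneracy condition at infinity. The theorem applies to Strebel graphs with uniform perimeters, to all $(p,q)$ minimal models, and to the Gromov–Witten free energy of smooth toric Calabi–Yau threefolds.

## 1 Introduction

In two-dimensional quantum gravity one sums over surfaces, and in the end over their topologies. Charbonnier, Eynard and David [CED] carried out the first sum for planar Strebel graphs with equal perimeters. They found the spectral curve of the model, showed that it degenerates to that of the $(3,2)$ minimal model, and pointed to higher genus as the next step. The contribution $F_g$ of genus $g$ is computed from the curve by topological recursion [EO1]. The same recursion governs matrix models, the other minimal models, and topological strings on toric Calabi–Yau threefolds.

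The sum over $g$ diverges, because $F_g$ typically grows like $(2g)!$. Since the work of David [Da] this growth has been attributed to instantons, whose actions are integrals of $y\,dx$. The precise conjecture is that $\sum\hbar^{2g-2}F_g$ is resurgent in the sense of Écalle: its Borel transform can be continued endlessly, with singularities only at periods [MSW, DMP, CESV, GM, IM]. The current study of non-perturbative topological strings and of their relation to BPS invariants rests on this conjecture; see [DK, Gu].

For general curves, the Borel transform is known to converge near the origin [Ey, BEG]. Global results are available when the $F_g$ have closed forms, as for the conifold and for curves of hypergeometric type [PS, IK]. They are also available for the rational curves attached to Painlevé equations, where a differential equation can be used; see [AMNO, P6] for recent summability theorems. To our knowledge, the literature contains no proof of the conjecture for general curves of positive genus, or for a toric threefold with a compact divisor.

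The purpose of this work is to prove the conjecture. We do not compute the Stokes constants, and we do not estimate the Borel transform at infinity.

For each direction of $\hbar$ we build an actual function from a $\bar\partial$-problem whose data are exponentially small. The main point is a rigidity property. Two admissible sets of data differ only by a gauge transformation and an exponentially small change of finitely many parameters. The functions attached to neighbouring directions are therefore expressed through each other, with periods as exponents, and this forces endless continuation.

Several ingredients are borrowed. The theta series and its kernel come from [EM, BE]. Our data are smoothed versions of spectral and exponential networks [GMN, ESW]; see [CLM] for such smoothings and [Ku] for the existence of networks. Hao and Neitzke [HN] proposed to build partition functions from networks. Airy parametrices belong to the Deift–Zhou method, used here in a $\bar\partial$ form [MM], and the one-form of section 5 is a variant of the Malgrange form [Be]. The idea that resurgence should follow from analytic wall-crossing data is due to Kontsevich and Soibelman [KoS].

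The plan is the following. We first fix the definitions and state the result. In a second part we compute the formal generating functions. The third part constructs the networks and proves their rigidity, and the fourth turns them into functions. Last, we carry out the continuation in the Borel plane. The examples are checked in an appendix.

## 2 Spectral curves and their free energy

### 2.1 General definitions – recursion, periods and resurgence

Let $\Sigma$ be a compact connected Riemann surface of genus $h$, with any symplectic basis of $H_1(\Sigma,\mathbb Z)$. We write $v=(v_1,\dots,v_h)$ for the normalized holomorphic forms, $\tau$ for the period matrix, $B$ for the normalized bidifferential and $E$ for the prime form [Fa].

Let $\Sigma^\circ$ be the complement of a finite set, and let each of $\Lambda_x,\Lambda_y$ be $0$ or $2\pi i\mathbb Z$. A **spectral curve** is a pair of holomorphic maps
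$$x:\Sigma^\circ\to\mathcal C=\mathbb C/\Lambda_x,\qquad y:\Sigma^\circ\to\mathbb C/\Lambda_y,$$
where $x$ is proper, of degree $d$. The function $X=x$ or $X=e^x$ extends to a map $\Sigma\to\mathbb P^1$. The function $y$ may have essential singularities at the punctures.

Let $R\subset\Sigma^\circ$ be the set of zeros of $dx$, assumed simple. Near $a\in R$, let $\sigma$ be the local involution, and put
$$\Phi_a(z)=\int_a^z y\,dx,\qquad f_a=\Phi_a-\Phi_a\circ\sigma .$$
The recursion starts from $\omega_{0,2}=B$ and reads
$$\omega_{g,n+1}(z_0,\mathbf z)=\sum_a\operatorname*{Res}_{z\to a}\frac{\int_{\sigma z}^zB(z_0,\cdot)}{2\,df_a(z)}\Big(\omega_{g-1,n+2}(z,\sigma z,\mathbf z)+\sum{}'\,\omega_{g_1,1+|\mathbf z_1|}(z,\mathbf z_1)\,\omega_{g_2,1+|\mathbf z_2|}(\sigma z,\mathbf z_2)\Big).$$
The inner sum runs over $g_1+g_2=g$ and $\mathbf z_1\sqcup\mathbf z_2=\mathbf z$, omitting $\omega_{0,1}$. We use the variable $s=1/\hbar$ and define the free energy by
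$$F(s)=\sum_{g\ge2}F_g\,s^{2-2g},\qquad F_g=\frac1{2-2g}\sum_a\operatorname*{Res}_a\Phi_a\,\omega_{g,1}.$$

Let $\mathbf S\subset\mathbb C^2$ be the full preimage of the curve $(x,y)(\Sigma^\circ)$. A **period** is the integral of $y\,dx$ along a closed path in $\mathbf S$. The path may change branch at a double point. The components of $\mathbf S$ are translates of each other, so the periods form a group $\Pi\subset\mathbb C$.

The Borel transform of $\sum_{k\ge0}c_ks^{-k-1}$ is $\sum c_k\xi^k/k!$; constant terms are ignored. We call the series **$\Pi$-resurgent** if this transform converges near $0$ and, for every $\ell$, there is a finite set $\Omega_\ell\subset\Pi$ such that the transform continues analytically along every path of length less than $\ell$ that starts at $0$ and then avoids $\Omega_\ell$. This is endless continuability in the sense of [CNP], with the singularities confined to $\Pi$.

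### 2.2 Restriction on the curves, statement of the result

A *difference* is a function $p(x)$ obtained by subtracting two local determinations of $y$, viewed as functions of $x$. We make three assumptions.

* **(H1)** The zeros of $dx$ are simple, and $dy\ne0$ at these points.
* **(H2)** The map $(x,y)$ is injective except at isolated double points, where exactly two branches meet, both unramified over $x$. The *special values* of $x$, namely its values at $R$ and at the double points, are uniformly separated.
* **(H3)** There is a constant $C$ such that, outside a compact subset of $\mathcal C$, every difference $p\not\equiv0$ satisfies $1+|p''|\le C(|p|+|p'|)$.

**Theorem 2.1.** *Under (H1)–(H3), the free energy $F$ is $\Pi$-resurgent.*

**Corollary 2.2.** *The conclusion holds for the following curves.*

1. *The curve of Strebel graphs with perimeter $L$ and face weight $0<\mu<\mu_c$, computed in [CED]:*
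$$x=z^2+\frac{u^2}{L^2},\qquad y=z-\frac\mu2\sum_{k\ge1}\frac{L^{2k}I_k(u)}{(2k-1)!!\,u^k}z^{2k-1},\qquad \mu L^2=\frac{u^2}{I_0(u)}.$$
2. *The Chebyshev curves $x=T_q(z)$, $y=T_p(z)$ of the $(p,q)$ minimal models.*
3. *Every curve $H(e^x,e^y)=0$ that is smooth and transverse to the toric boundary of its two-dimensional Newton polygon, provided $x$ is proper with simple ramification.*

The remodeling theorem [EO2, FLZ] identifies the Gromov–Witten free energies of genus $g\ge2$ of a smooth semi-projective toric Calabi–Yau threefold with $(-1)^{g-1}F_g$. Here $F_g$ belongs to the mirror curve, with generic framing and near large radius, and this curve is of type 3. The topological string series of these threefolds, for instance of local $\mathbb P^2$, is therefore resurgent.

## 3 Formal generating functions

### 3.1 Reduction to intersection numbers

Near $a\in R$ choose the coordinate $\zeta$ with $f_a=-\frac23\zeta^3$, so that $\sigma\zeta=-\zeta$. The Kontsevich–Witten tau function is
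$$\mathcal T(q)=\exp\sum_{g,n}\frac{s^{2-2g-n}}{n!}\sum_{d_i}\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g\prod_i(2d_i+1)!!\,q_{2d_i+1}=1+\frac1s\Big(\frac{q_1^3}6+\frac{q_3}8\Big)+\cdots$$
Near $(a,a')$, expand
$$B-\delta_{aa'}\frac{d\zeta\,d\zeta'}{(\zeta-\zeta')^2}=\sum_{k,l\ge1}b_{ak,a'l}\,d(\zeta^k)\,d(\zeta'^l).$$
Put $\Delta=\frac12\sum b_{ak,a'l}\,\partial_{ak}\partial_{a'l}$, where $\partial_{ak}=\partial/\partial q_{ak}$. For a form $\varrho$ with expansions $\sum_kq_{ak}\,d(\zeta^k)$ at the points of $R$, define
$$Z[\varrho]=e^{\Delta}\prod_a\mathcal T(q_a).$$

Let $k_\nu(u)=\sqrt{2u/\pi}\,e^uK_\nu(u)$, with $K_\nu$ the modified Bessel function, and define the operator
$$G\big(\psi_0(\zeta^2)+\zeta\psi_1(\zeta^2)\big)=k_{1/3}(s\zeta^3/3)\,\psi_0+\zeta\,k_{2/3}(s\zeta^3/3)\,\psi_1 .$$
We write $\hat G=1+O(1/s)$ for its formal expansion. We use three known facts.

* **(K1)** The dilaton equation: $s\partial_s\mathcal T=(\frac1{24}-\frac s3\partial_{q_3})\mathcal T$.
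* **(K2)** The polar part at $a$ of $\sum_{g\ge1}s^{1-2g}\omega_{g,1}$ is $\sum_k(\partial_{ak}\log Z)[0]\,\zeta^{-k-1}d\zeta$. This is the case $n=1$ of the sum over graphs in [DOSS, §3].
* **(K3)** The series $\hat G^{-1}\big(e^{\sum q_k\zeta^k}\,\mathcal T(q_k-\zeta^{-k}/k)\big)$ contains no negative power of $\zeta$. This says that $\mathcal T$ corresponds to the Airy point of the Sato Grassmannian [KaS, Ko].

Since $\mathcal T$ does not depend on the even times, only the odd part $-\zeta^3/3$ of $\Phi_a$ contributes to $F_g$. Hence (K1) and (K2) give $Z[0]=e^F$.

### 3.2 The theta series and its kernel

For $\beta\in\mathbb C^h$, set
$$T(\beta)=\sum_{n\in\mathbb Z^h}e^{i\pi n\cdot\tau n+2\pi i n\cdot\beta}\,Z[2\pi i\,n\cdot v]=\theta(\beta)+O(1/s).$$
Each coefficient is entire in $\beta$, and
$$e^F=\int_{[0,1]^h}T(\beta)\,d\beta.\tag{3.1}$$

Assume $\theta(\beta)\ne0$. Let $\mathcal L$ be the bundle of twisted half-differentials of which $\theta(\beta+\int_w^zv)/E(z,w)$ is a meromorphic section in $z$. It has degree $h-1$ and no holomorphic section [Fa]. Hence $\mathcal E=X_*\mathcal L$ is isomorphic to $\mathcal O(-1)^d$. Define
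$$K(z,w)=\frac1{T(\beta)E(z,w)}\sum_ne^{i\pi n\cdot\tau n+2\pi in\cdot(\beta+\int_w^zv)}\,Z\Big[2\pi i\,n\cdot v+\int_w^zB\Big],$$
and $W(w)=d_z(EK)|_{z=w}$.

**Lemma 3.1.** *Order by order, $K(\cdot,w)$ is a section of $\mathcal L$ with a simple pole at $w$ and no other pole outside $R$. The series $\hat G^{-1}(K/\sqrt{d\zeta})$ is holomorphic at each $a\in R$. Moreover*
$$\partial_s\log T=\sum_a\operatorname*{Res}_a\Phi_aW+\frac{|R|}{24s}.\tag{3.2}$$

*Proof.* When $z$ goes around $B_j$, the form $\int_w^zB$ increases by $2\pi iv_j$. The term $n$, divided by $E$, becomes $e^{-2\pi i\beta_j}$ times the term $n+e_j$. So $K$ has the same multipliers as its leading term.

Near $a$, write
$$E(z,z')=\frac{(\zeta-\zeta')\,e^{r(\zeta,\zeta')}}{\sqrt{d\zeta\,d\zeta'}},$$
with $r$ symmetric and zero on the diagonal. For $\lambda=\sum_kq_{ak}\zeta^k$ we have
$$e^{\Delta}(e^\lambda P)(q)=e^{\lambda(q)+\frac12b(\lambda,\lambda)}\,(e^\Delta P)(q+b\lambda).$$
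Here $\frac12b(\lambda,\lambda)=-r(\zeta,0)$, and $b\lambda$ lists the coefficients of the integral from $a$ to $z$ of the regular part of $B$.

Take for $q$ the coefficients of $2\pi in\cdot v+\int_w^aB$, with the pole $d\zeta/\zeta$ at $a$ removed. The exponential prefactor is then $e^{2\pi in\cdot\int_a^zv}E(a,w)/E(z,w)$. Take
$$P=\mathcal T(q_{ak}-\zeta^{-k}/k)\prod_{a'\neq a}\mathcal T(q_{a'}).$$
The shift $-\zeta^{-k}/k$ accounts for the pole of $\int_w^zB$ at $z$. Thus $e^\Delta(e^\lambda P)(q)$ is the term $n$ of $K/\sqrt{d\zeta}$, up to a factor independent of $z$. Fact (K3) gives the regularity.

Finally, $\operatorname{Res}_a\zeta^kW$ is obtained by applying $\partial_{ak}$ to each term of $T$ and dividing by $T$. So (K1) gives (3.2). ∎

## 4 Networks

Fix a direction $\vartheta=\arg s$ and write $\Re f=\operatorname{Re}(e^{i\vartheta}f)$. The constants $c,\rho>0$ below depend only on the curve, and $\kappa>0$ is small compared with them. In this section all coefficients may depend holomorphically on $\beta$. Supports and orders are understood uniformly in $\beta$, and exponents do not depend on it.

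### 4.1 Discs and flat frames

We write $\lambda U$ for the disc concentric with $U$ and $\lambda$ times as large. Around each special value take a *special disc* $U$ of a fixed small radius, with the discs $4U$ disjoint. Add *ordinary discs* of a smaller fixed radius, whose fourfold enlargements avoid the special $\frac14U$, so that all the discs $\frac12U$ form a locally finite cover of $\mathcal C$.

The radii can be chosen so that, on each $3U$ with centre $b$, every difference is of one of four kinds (appendix A):

* **(I)** $|p(b)|\ge c$ and $|p/p(b)-1|\le\frac12$.
* **(II)** The two sheets meet at a double point, and $p\,dx=\pm d(w^k)$ with $k\ge2$.
* **(III)** $p\equiv0$.
* **(IV)** $p\,dx=\pm df_a$.

The coordinates $w$ and $\zeta^2$ are close to multiples of $x-b$, with derivatives bounded below. Only finitely many values of $k$ occur. We let $\vartheta$ range over the circle $\mathbb R/2\pi k_0\mathbb Z$, where $k_0$ is a common multiple of them.

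Off $R$, the bundle $\mathcal L$ has a flat connection $d_{\mathcal L}$ for which $\sqrt{dx}$ is flat. On an unramified sheet over a disc, the *flat coordinate* of a section $\psi$ is $e^{s\int y\,dx}\psi/\sqrt{dx}$.

At a ramification point we use $G$ instead. For $\arg s=\vartheta$, take the principal branches of the $k_\nu$, and continue to nearby $\arg s$. The connection formula for $K_\nu$ shows that $G$ jumps across the three rays $e^{i\vartheta}f_a>0$ by
$$G_+=(1+\mathsf n_j)G_-,\qquad j=1,2,3.$$
On the sheet of the ray, $(\mathsf n_j\psi)(z)$ is a nonzero constant times $e^{-sf_a(z)}\psi(\sigma z)$. On the other sheet it is $0$. We smooth the jumps by setting $\mathsf G=(1+\chi_j\mathsf n_j)G_-$, where $\chi_j$ is a function of $\arg(e^{i\vartheta}f_a)$ rising from $0$ to $1$ within $(-\frac\pi8,\frac\pi8)$.

Let $\mathcal E_s$ be $\mathcal E$ reglued by $\mathsf G$. Its smooth sections near $a$ are $\mathsf G(\psi_0+\zeta\psi_1)\sqrt{d\zeta}$, with $\psi_0,\psi_1$ smooth in $x$. Standard properties of Airy functions give the following.

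* In any one sector, the $2\times2$ matrix of $e^{s\Phi_a}G/\sqrt{dx}$ is, up to invertible holomorphic factors, an Airy Wronskian matrix in the variable $(s/2)^{2/3}\zeta^2$. It extends holomorphically and invertibly over the disc. We use it to define the two flat coordinates.
* In this *flat frame* the $\mathsf n_j$ are constant nilpotent matrices with three distinct kernels. So $1,\mathsf n_1,\mathsf n_2,\mathsf n_3$ is a basis of the $2\times2$ matrices.
* The matrix of $\mathsf G/\sqrt{dx}$ and its inverse are bounded by a power of $|s|$. Away from $a$, $\mathsf G$ has the Gevrey-1 asymptotic expansion $\hat G$, together with its derivatives.

### 4.2 The algebra of exponentials

Off the branch values, number the sheets $z_1(x),\dots,z_d(x)$ locally. An **exponent** of type $ij$ is a function $f(x)=\int y\,dx$. The path runs in $\mathbf S$ from a lift of $z_j(x)$ to a lift of $z_i(x)$ with the same first coordinate, and varies continuously with $x$. Thus $f'$ is a difference, and constant exponents are periods.

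A **term** is $\alpha e^{-sf}$, where $\alpha$ is a smooth form, independent of $s$, with values in $\operatorname{Hom}(\mathcal L_{z_j},\mathcal L_{z_i})$. Sums of terms with constant exponents are called **abelian**. They are diagonal, and their coefficients are forms on $\Sigma^\circ$.

Let $\mathcal A$ be the algebra of $\operatorname{End}\mathcal E_s$-valued forms on $\mathcal C$ with two properties. Off the branch values they are locally finite sums of terms. Near a branch value they are, in the flat frame, finite sums $\sum\alpha(x)e^{-s(\mathrm{const}+\lambda x)}$ with $\lambda\in\Lambda_y$ and $\alpha$ smooth. Elements have compact support unless stated otherwise. We put
$$\nabla(\alpha e^{-sf})=(d_{\mathcal L}\alpha)\,e^{-sf}.$$

An element has **order** at least $m$ if $\Re f\ge m$ on the support of each of its terms. These lower bounds add under products.

Over a disc, each element decomposes uniquely into forms with values in **blocks**. A block is the space of constant matrices, in the flat frame, between two given components of $x^{-1}(U)$, multiplied by a fixed exponential. Blocks are of the four kinds above, those of kind (III) being on unramified sheets.

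For $\mathsf v$ in a block, let $o(\mathsf v,x)$ be the least $\Re f(x)$ among the terms of $\mathsf v$ that are nonzero at $x$. The factors $(1+\chi_j\mathsf n_j)^{\pm1}$ have order at least $0$, so they do not affect $o$. Hence $o(\mathsf v,\cdot)$ is continuous and piecewise equal to $\Re f$, for exponents $f$ of the block. Two cases matter.

* In kind (I), let $e$ be the unit vector with $e^{i\vartheta}p(b)e>0$. Every $o(\mathsf v,\cdot)$ increases in the direction $e$ at rate at least $c/2$.
* In kind (IV), write $\mathsf v=e^{-s\omega}\mathsf v_0$ with $\omega\in\Pi$. The locus $\Re f_a\ne0$ consists of three sectors of the $x$-disc. In the $j$-th one,
$$o(\mathsf v,x)=\Re\omega+\begin{cases}|\Re f_a|&\text{if }\mathsf v_0\in\mathbb C\mathsf n_j,\\ 0&\text{if }\mathsf v_0\notin\mathbb C\mathsf n_j\text{ and }\operatorname{Tr}\mathsf n_j\mathsf v_0=0,\\ -|\Re f_a|&\text{otherwise.}\end{cases}\tag{4.1}$$

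We shall also use power series in parameters $t=(t_j)$. **Each $t_j$ is given order $10\kappa$.** There may be infinitely many parameters, but every object is compactly supported once all but finitely many are set to zero.

### 4.3 The seed

For a one-form $\mathfrak a$, write $\mathfrak F(\mathfrak a)=\nabla\mathfrak a+\mathfrak a\wedge\mathfrak a$ and $\mathfrak a^g=g^{-1}\mathfrak ag+g^{-1}\nabla g$. On each special disc fix a cutoff $\chi$ equal to $1$ on $\frac32U$ and supported in $2U$. The **seed** $\mathfrak s(t)$ is the sum of three contributions.

*Ramification points.* They contribute $\mathfrak a_0=-\sum\chi\,d\chi_j\,\mathsf n_j$. On a special disc $\frac32U$, the derivation $\nabla_0=\nabla+[\mathfrak a_0,\cdot]$ is the exterior derivative of the coefficients in the flat frame. So it preserves $\mathcal A$. The form $\mathfrak a_0$ has order at least $0$, and at least $c$ outside the special discs $\frac14U$.

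*Cycles.* They contribute $\sum t_j\gamma_j$. The $\gamma_j$ are closed forms that represent a basis of $H^1_c(\Sigma^\circ)$ and vanish over the special discs $3U$.

*Double points.* On the two sheets put $\mathsf e=e^{-sw^k}E_{12}$, $\mathsf f=e^{sw^k}E_{21}$ and $\mathsf h=[\mathsf e,\mathsf f]$, where the $E_{ij}$ are flat matrix units. Let $\varphi=\arg w+\vartheta/k$. Let $b_j(\varphi)$ be a bump of integral one, supported within $\pi/8k$ of $j\pi/k$. Consider
$$\Big(\frac{\nu\,\mathsf h}{2\pi}+\chi\sum_{j=0}^{2k-1}t_jb_j(\varphi)\,\mathsf e_j\Big)d\varphi,\qquad \mathsf e_j=\begin{cases}\mathsf e&j\text{ even},\\ \mathsf f&j\text{ odd}.\end{cases}\tag{4.2}$$
We require trivial holonomy around $w=0$. To first order this reads $\nu\mathsf h+\sum t_j\mathsf e_j=0$. So it determines $t_{2k-2}$, $t_{2k-1}$ and $\nu=O(t^2)$ as holomorphic functions of the other $2k-2$ parameters.

Near $w=0$, (4.2) is then $\mathsf k^{-1}\nabla\mathsf k$, with $\mathsf k$ a function of $\varphi$ in the flat frame and $\mathsf k(0)=1$. In the disc $|w|^k\le\kappa$ we smooth it by multiplying $\log\mathsf k$ by a radial cutoff that vanishes near $0$. We extend the diagonal part beyond $3U$ as $\nu$ times a closed form with compact support, vanishing on all other components over the special discs $3U$. This is possible because the two fluxes are opposite.

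Choose $\rho\le1$ such that $\Re f\ge5\rho$ for all off-diagonal terms of the seed outside the special discs $U$, also when their angular supports are doubled. The seed has three properties.

**(S1)** $\mathfrak s-\mathfrak a_0\in\mathcal A$ has order at least $9\kappa$, and $\mathfrak F(\mathfrak s)$ has order at least $5\rho$.

**(S2)** $\mathfrak s_j=\partial_{t_j}\mathfrak s(0)$ has order at least $-\kappa$, and $\nabla_0\mathfrak s_j$ has order at least $5\rho$. At a double point, $k-1$ of the $\mathfrak s_j$ lie in the block $\mathbb C\mathsf e$. Their primitives on $U$ are constant on each of the $k$ components of $\{\Re w^k<-\kappa\}$. Together with the constants, they span all $k$-tuples of values. The analogous statement holds for $\mathsf f$.

**(S3)** For $\vartheta'$ near $\vartheta$, a gauge transformation $g_0$ carries $\mathfrak s_\vartheta(t)$ to $\mathfrak s_{\vartheta'}(t^*)$, up to order $5\rho$. Here $t\mapsto t^*$ is a local biholomorphism fixing $0$, which acts separately on the parameters of each double point.

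Only (S3) needs an argument. At a ramification point take $g_0=1+\sum\chi\,(\chi_j-\chi_j')\,\mathsf n_j$. Near $a$ it intertwines the two operators $\mathsf G$, so it identifies the two versions of $\mathcal E_s$ and of $\mathcal A$, and it preserves orders.

At a double point, let $\epsilon=(\vartheta'-\vartheta)/k$, and take $g_0=\mathsf k^{-1}\mathsf k'e^{-\nu\epsilon\mathsf h/2\pi}$, with $\mathsf k,\mathsf k'$ the smoothed matrices of the two directions. This gives $t_j^*=e^{\pm\nu\epsilon/\pi}t_j$. Outside the smoothing disc, $g_0-1$ is supported near the bumps and is a multiple of $\mathsf e_j$ near the $j$-th one. We may therefore cut it off by $\chi$.

### 4.4 The linear problem

**Lemma 4.1.** *Let $\mathfrak f$ be a two-form of order at least $m$, compactly supported in a disc $U$, with values in one block. Then $\mathfrak f=d\mathfrak b$ on $U$, with $\mathfrak b$ of order at least $m-\kappa$. If $\mathfrak f$ is supported in $\frac12U$, then outside $\frac34U$ the form $\mathfrak b$ is abelian up to order $m+\kappa$.*

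Here and in the next proof, $d$ acts on the coefficients in a block.

*Proof.* The functions $o(\mathsf v,\cdot)$ are equicontinuous. By a fine partition of unity we may assume that $\mathfrak f=\alpha\mathsf v$, with $\alpha$ scalar and supported near a point $x_0$, and $o(\mathsf v,x_0)\ge m-\kappa/3$. Such a form can be moved to the end of any path, by adding the differential of a form supported in a thin neighbourhood of the path. It is thus enough to move $\mathsf v$ out of $U$ along paths on which its order does not decrease.

In kind (I), follow the direction $e$. In kind (II), follow a path of steepest ascent of $\Re f$, through the critical point if necessary. In kind (III), follow any path.

In kind (IV), if $x_0$ lies in the $j$-th sector and $\mathsf v_0\in\mathbb C\mathsf n_j$, follow the steepest ascent. Otherwise move to the centre along a ray of constant $\arg\zeta$, which (4.1) permits. There, decompose $\mathsf v_0$ in the basis $1,\mathsf n_1,\mathsf n_2,\mathsf n_3$. Move each $\mathsf n_j$ out along its own ray, and the identity along any path.

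Between $\frac12U$ and the exterior of $\frac34U$, every non-abelian piece gains an amount bounded below independently of $\kappa$. ∎

Write $\operatorname{Tr}_0$ for the part of the trace with constant exponents.

**Lemma 4.2.**

*(a) Let $\mathfrak f\in\mathcal A$ be a two-form of order at least $m$ with $\int\operatorname{Tr}_0\mathfrak f=0$. Then $\mathfrak f=\nabla_0\mathfrak b$ up to order $m+\kappa$, with $\mathfrak b$ of order at least $m-\kappa$.*

*(b) Let $\mathfrak b\in\mathcal A$ be a one-form of order at least $m$, with $\nabla_0\mathfrak b$ of order at least $m+3\kappa$. Then*
$$\mathfrak b=\nabla_0\lambda+\sum_ju_j\mathfrak s_j\quad\text{up to order }m+\kappa .$$
*The sum is finite, each $u_j$ is a finite combination of the $e^{-s\omega}$ with $\omega\in\Pi$, and $\lambda$ and the $u_j$ have order at least $m-\kappa$.*

*Proof.* Let $\Sigma'$ be $\Sigma^\circ$ minus the preimages of the closed special discs $\frac14U$. It is connected. Over it we may exchange $\nabla$ and $\nabla_0$ freely, since $\mathfrak a_0$ has order at least $c$ there.

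(a) Use a partition of unity, apply Lemma 4.1, and cut off each primitive outside $\frac34U$. Up to order $m+\kappa$, what remains is $\sum e^{-s\omega}\mathfrak f_\omega$, with $m-\kappa\le\Re\omega<m+\kappa$ and $\mathfrak f_\omega$ compactly supported in $\Sigma'$. The hypothesis and Stokes' formula give $\int\mathfrak f_\omega=0$. So $\mathfrak f_\omega$ has a primitive with compact support in $\Sigma'$.

(b) *Local primitives.* We shall subtract multiples of the $\mathfrak s_j$ of the double points, and then find on each $\frac34U$ an element $\lambda_U$ such that
$$\operatorname{ord}\lambda_U\ge m-\kappa,\qquad \operatorname{ord}(\mathfrak b-\nabla_0\lambda_U)\ge m+2\kappa.\tag{4.3}$$
We work block by block, taking $\lambda_U=0$ in blocks where $\mathfrak b$ vanishes. In kinds (II)–(IV), we first apply Lemma 4.1 to a cutoff of $d\mathfrak b$. This changes $\mathfrak b$ by a form of order at least $m+2\kappa$ and makes it closed on a disc containing $\frac34U$. We take this disc round in $w$, $x$ or $\zeta^2$, respectively.

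In kind (II), $f=\omega\pm w^k$ with $\omega\in\Pi$. If $\Re\omega<m$, the set $\{\Re f<m\}$ is connected, and we take the primitive that vanishes on it. If $\Re\omega\ge m$, the set $\{\Re f<m-\kappa\}$ is empty or has $k$ components. By (S2), after subtracting multiples of $e^{-s\omega}\mathfrak s_j$ there is a primitive vanishing on all of them.

We make these subtractions globally, before treating the other blocks. Afterwards $\mathfrak b$ has order at least $m'=m-\kappa$, and $\nabla_0\mathfrak b$ still has order at least $m+3\kappa$.

In kind (III), any primitive will do.

In kind (IV) we use (4.1). If $\Re\omega<m'$, then $\mathfrak b$ vanishes on the connected central region $\Re\omega+|\Re f_a|<m'$, and is a multiple of $\mathsf n_j$ on the rest of the $j$-th sector. We take the primitive that vanishes at the centre. If $\Re\omega\ge m'$, having order at least $m'$ means that $\operatorname{Tr}(\mathsf n_j\,\cdot)$ vanishes on a certain connected or empty subset of the $j$-th sector, for each $j$. The $\mathsf n_j$ are independent, so the constant of integration can be chosen to achieve this.

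In kind (I), let $r$ be the radius of $U$ and put
$$\lambda_U(x)=\int_0^{r/4}(\iota_e\mathfrak b)(x-ue)\,du.$$
By the homotopy formula, $\mathfrak b-d\lambda_U$ is the translate of $\mathfrak b$ by $re/4$, plus an integral of translates of $\iota_ed\mathfrak b$. Orders increase in the direction $e$ at rate at least $c/2$, so (4.3) holds.

*Gluing.* Let $x\in\frac12U\cap\frac12U'$ with $U\neq U'$. One of the two discs is ordinary. Consider a term of $\lambda_U-\lambda_{U'}$ with $\Re f(x)<m+2\kappa$. By (4.3), its coefficient is flat wherever $\Re f<m+2\kappa$. If $f$ is not constant, it is of kind (I) on the ordinary disc. Moving in the direction $-e$, we reach $\Re f<m-\kappa$ inside $\frac34U\cap\frac34U'$. So the coefficient is zero.

Hence, up to order $m+2\kappa$, the $\lambda_U$ differ by locally constant abelian elements. Patch them into $\lambda$ by a partition of unity subordinate to the discs $\frac12U$. Up to that order,
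$$\mathfrak b-\nabla_0\lambda=\sum e^{-s\omega}\mathfrak b_\omega,$$
where the $\mathfrak b_\omega$ are closed one-forms with compact support in $\Sigma'$.

Write $\mathfrak b_\omega=\sum c_j\gamma_j+d\mu_\omega$, with $\mu_\omega$ compactly supported in $\Sigma^\circ$. The function $\mu_\omega$ is locally constant off $\Sigma'$. So it belongs to $\mathcal A$ and commutes with $\mathfrak a_0$ off $\Sigma'$. Adding $\sum e^{-s\omega}\mu_\omega$ to $\lambda$ ends the proof. ∎

### 4.5 Existence and rigidity

Fix $M\geq 10$. We discard terms of order larger than $M$, so that all power series become polynomials. A **network** is a one-form $\mathfrak a(t)$ such that $\mathfrak a-\mathfrak s\in\mathcal A$ has order at least $4\rho$ and $\mathfrak F(\mathfrak a)$ has order at least $M$.

A *parameter set* $I$ consists of the parameters of the cycles and of finitely many double points.

**Proposition 4.3.** *For every $\vartheta$ there is a network $\mathfrak a_\vartheta$. Fix one for each $\vartheta$, and let $t$ be supported in a parameter set $I$. For every $\vartheta'$ close enough to $\vartheta$, there are a gauge transformation $g$ and finitely many scalars $u_j(s,t)$ such that*
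$$\mathfrak a_\vartheta(t)^{g_0g}=\mathfrak a_{\vartheta'}(t^*+u)\quad\text{up to order }M-1 .$$
*Orders are measured in the direction $\vartheta'$. The $u_j$ are finite combinations of monomials $t^\alpha e^{-s\omega}$ with $\omega\in\Pi$. Both $g-1$ and $u$ have order at least $2\rho$.*

*Proof.* Start from $\mathfrak a=\mathfrak s$, and suppose that $\mathfrak F(\mathfrak a)$ has order at least $m\ge5\rho$. Since $\operatorname{Tr}\mathfrak F=\nabla\operatorname{Tr}\mathfrak a$, Lemma 4.2(a) applies to each coefficient in $t$ and gives a form $\mathfrak b$. Then
$$\mathfrak F(\mathfrak a-\mathfrak b)=\big(\mathfrak F(\mathfrak a)-\nabla_0\mathfrak b\big)-[\mathfrak a-\mathfrak a_0,\mathfrak b]+\mathfrak b\wedge\mathfrak b$$
has order at least $m+\kappa$, by (S1). Finitely many steps produce a network.

The exponents of $\mathfrak a_\vartheta(t)$ are bounded on their supports. So for $\vartheta'$ close to $\vartheta$, orders change by less than $\kappa$. By (S3), the form
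$$\mathfrak b=\mathfrak a_\vartheta(t)^{g_0g}-\mathfrak a_{\vartheta'}(t^*+u)$$
has order at least $3\rho$ when $g=1$ and $u=0$.

Suppose it has order at least $m$, with $3\rho\le m<M-1$. Subtracting the two curvatures shows that $\nabla_0\mathfrak b$ has order at least $m+3\kappa$. Lemma 4.2(b) gives $\lambda$ and $u'$. Replace $g$ by $g(1-\lambda)$ and $u$ by $u+u'$. This subtracts $\nabla_0\lambda+\sum u'_j\mathfrak s_j$ from $\mathfrak b$.

Every other new term contains $\lambda$ or $u'$ together with a further factor: a parameter, a copy of $\lambda$, $u$ or $u'$, or a correction to the seed. Its order is therefore at least $m+\kappa$. We conclude after finitely many steps. ∎

## 5 From networks to functions

We now let $s$ be a large number with argument near $\vartheta$. We let finitely many $t_j$ be numbers with $|t_j|\le e^{-10\kappa|s|}$, and set the others to zero. By the bounds of section 4.1, an element of order at least $m$ in the direction $\arg s$ is $O(|s|^Ce^{-m|s|})$, and so are its derivatives in $x$. Near $R$, norms are taken in the frame $(\psi_0,\psi_1)$.

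### 5.1 Definition of the one-form

Choose smooth single-valued functions $y_0$ and $\Phi_0$ on $\Sigma^\circ$ as follows. Over the special discs $3U$, $y_0$ is a determination of $y$, with equal values at the two points of each double point. The function $\Phi_0$ is supported in the ramified components over the discs $3U$, and equals $\int_a^zy_0\,dx$ on them over $2U$. Put
$$\eta=dy-dy_0,\qquad\varpi=y_0\,dx-d\Phi_0,\qquad \mathbb D=d_{\mathcal L}+s\,y_0\,dx+\mathfrak a .$$
The diagonal forms $\eta$ and $\varpi$ need not have compact support. The flat frame shows that $\mathbb D$ is a smooth connection on $\mathcal E_s$ over $\mathcal C$. Its $(0,1)$ part is a holomorphic structure, equal to that of $\mathcal E$ outside a compact set.

Identify $\mathcal E$ with $\mathcal E_s$ by $1+\chi(\mathsf G-1)$. Then $\mathbb D^{0,1}=\bar\partial+A$, where $A$ has compact support and is $O(1/s)$ in every $C^k$ norm. Trivialize $\mathcal E(\infty)$. The equation
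$$\bar\partial Y+AY=0,\qquad Y(\infty)=1,$$
is solved by a Neumann series, since the Cauchy transform is bounded on Hölder spaces over a compact set. The columns of $Y$ form a global holomorphic frame.

Let $d_Y$ be the connection for which they are flat, and put $J=\mathbb D-d_Y$. This form has type $(1,0)$ and is holomorphic in $(s,t)$. It is bounded, and Lipschitz in $\mathfrak a$, with constants polynomial in $|s|$.

We need two more derivations of $\mathcal A$. The first, $D$, multiplies a term of type $ij$ by $f'-y_0(z_i)+y_0(z_j)$. On the terms of a trace, this factor is a constant in $\Lambda_y$. We let $D^{-1}$ divide by it when it is nonzero, and give zero otherwise. The second, $\delta$, is either $\partial_s+[\Phi_0,\cdot]$ or one of the $\partial_{t_j}$. We put $\delta s=1$ in the first case and $\delta s=0$ in the second. Define
$$\mathfrak m=D\mathfrak a-\eta,\qquad\mathfrak e=\delta\mathfrak a+\delta s\,\varpi,$$
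$$\Xi_\delta[\mathfrak a]=\int_{\mathcal C}\operatorname{Tr}(J\wedge\mathfrak e)-\int_{\mathcal C}D^{-1}\operatorname{Tr}(\mathfrak m\wedge\mathfrak e).\tag{5.1}$$
Both integrands are compactly supported. They are smooth because $D\mathfrak a_0=\delta\mathfrak a_0=0$. The second integral vanishes when $y$ is single-valued.

The $\Xi_\delta$ are the components of a one-form $\Xi$ in $(s,t)$. By the chain rule, a substitution $t\mapsto t^*+u(s,t)$ in $\mathfrak a$ pulls $\Xi$ back. Changing $\mathfrak a$ at order $M-1$ changes $\Xi$ by $O(e^{-(M-2)|s|})$.

### 5.2 Gauge invariance

**Lemma 5.1.** *Let $g$ be either of the gauge transformations in Proposition 4.3. Put $P=(Dg)g^{-1}$, $Q=(\delta g)g^{-1}$ and $\nabla_{\mathfrak a}=\nabla+[\mathfrak a,\cdot]$. Then*
$$\Xi_\delta[\mathfrak a^g]-\Xi_\delta[\mathfrak a]=s\int dx\wedge\operatorname{Tr}_0\big(P(\mathfrak e+\nabla_{\mathfrak a}Q)-\mathfrak mQ\big)+O(e^{-(M-2)|s|}).$$
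*The formula holds without error for any $g$ such that $g^{\pm1}-1\in\mathcal A$ and $\mathfrak F(\mathfrak a)$ vanishes on the support of $g-1$.*

*Proof.* One checks on a single term that
$$[\mathbb D,\cdot]=\nabla_{\mathfrak a}-s\,dx\wedge D,\qquad [D,\nabla]=-[\eta,\cdot],\qquad[\delta,\nabla]=\delta s\,\big([\varpi,\cdot]+dx\wedge D\big).$$
We neglect $\mathfrak F$ and the truncation of $g^{-1}$, which account for the error. Since $dx\wedge dy_0=-dx\wedge\eta$, we obtain
$$\mathbb D^2=-s\,dx\wedge\mathfrak m,\qquad\nabla_{\mathfrak a}\mathfrak m=0,\qquad\nabla_{\mathfrak a}\mathfrak e=-\delta s\,dx\wedge\mathfrak m .$$
Also $[\mathbb D,J]=\mathbb D^2$, because $d_Y$ is flat and $J\wedge J=0$. Up to an overall conjugation, the gauge transformation acts by
$$J\mapsto J+sP\,dx,\qquad\mathfrak m\mapsto\mathfrak m+\nabla_{\mathfrak a}P,\qquad\mathfrak e\mapsto\mathfrak e+\nabla_{\mathfrak a}Q+\delta s\,P\,dx .$$

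Let $\alpha=\operatorname{Tr}(P(\mathfrak e+\nabla_{\mathfrak a}Q)-\mathfrak mQ)$. Integration by parts gives
$$\int\operatorname{Tr}(J\wedge\nabla_{\mathfrak a}Q)=-s\int dx\wedge\operatorname{Tr}(\mathfrak mQ).$$
So the first integral in (5.1) changes by $s\int dx\wedge\alpha$.

The form $\operatorname{Tr}(\mathfrak m\wedge\mathfrak e)$ changes by $\nabla\alpha+\frac12\delta s\,\nabla(\operatorname{Tr}P^2)\wedge dx$. On traces, $\nabla=d+s\,dx\wedge D$. So the second integral changes by $s\int dx\wedge DD^{-1}\alpha$. The difference of the two changes is the stated one. ∎

### 5.3 Asymptotics and change of direction

Let $\ell\ge6$ be given. We now fix the constants:
$$M=\ell+4,\qquad N_0=\lceil2M/\rho\rceil+2,\qquad n_*=\lceil2\ell/\rho\rceil,\qquad N=(n_*+1)N_0 .$$
We take $\kappa$ so small that $10\kappa(N+3)\le\rho$. By Cauchy's inequality, extracting a Taylor coefficient of degree at most $N$ in $t$ then costs at most a factor $O(e^{\rho|s|})$.

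For $0\le n\le n_*+1$, let $V_\vartheta(n,I)$ be the $\mathbb C[s]$-module generated by $1$ and by the Taylor coefficients at $t=0$, of degree at most $nN_0$, of the components of $\Xi[\mathfrak a_\vartheta]$ restricted to $I$.

**Lemma 5.2.** *The elements of $V_\vartheta(n,I)$ are holomorphic and of polynomial growth for large $s$ in a sector around $\vartheta$. The $s$-component of $\Xi$ at $t=0$ has the Gevrey-1 asymptotic expansion*
$$-2\pi i\Big(\partial_s\log T-\frac{|R|}{24s}\Big),\tag{5.2}$$
*locally uniformly in $\beta$ for $\theta(\beta)\neq0$.*

*Proof.* Replacing $\mathfrak a_\vartheta$ by the untruncated seed changes these Taylor coefficients by $O(e^{-\rho|s|})$ in a sector around $\vartheta$. So it is enough to treat the seed.

Changing the size of the smoothing disc at a double point is a gauge transformation on whose support $\mathfrak F=\mathfrak m=P=0$. By Lemma 5.1 it does not change $\Xi[\mathfrak s]$. To estimate $\Xi[\mathfrak s]$ at a given $s$, we may therefore smooth in the disc $|w|^k\le1/|s|$. Then $\mathfrak s-\mathfrak a_0$ and its first few derivatives in $x$ are $O(|s|^C|t|)$. The Neumann series converges for $|t|\le|s|^{-C-1}$, and Cauchy's inequality gives polynomial growth.

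At $t=0$, the form $A$ has a Gevrey-1 expansion, obtained by replacing $\mathsf G$ by $\hat G$ and dropping $\mathfrak a_0$. In a Banach algebra, such expansions are stable under products and under inversion of $1+O(1/s)$. So $Y$ has one, locally uniformly in $\beta$.

By Lemma 3.1, $(X-X(w))K(\cdot,w)$ is a formal holomorphic section of $\mathcal E_s(\infty)$. It is therefore annihilated by the formal connection $d_Y$. Above $X(w)$ it vanishes on every sheet but that of $w$. It follows that, outside the discs $2U$, the diagonal of $J$ has the expansion $sy_0\,dx+W+\mathrm{const}\cdot dx$.

Here $\mathfrak e=\varpi$, and the second integral in (5.1) vanishes. The expansion of the $s$-component is thus
$$-\int_\Sigma W\wedge d\Phi_0=-2\pi i\sum_a\operatorname*{Res}_a\Phi_aW,$$
and (3.2) concludes. ∎

**Proposition 5.3.** *Let $n\le n_*$, and fix $I$ and $\vartheta$. For each $\vartheta'$ close enough to $\vartheta$, there are a parameter set $I'$ and finitely many periods $\omega$ with $\operatorname{Re}(e^{i\vartheta'}\omega)\ge\rho$, such that on the ray $\arg s=\vartheta'$ the modules $V_\vartheta(n,I)$ and $V_{\vartheta'}(n,I)$ coincide modulo*
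$$\sum_\omega e^{-s\omega}\,V_{\vartheta'}(n+1,I')+O\big(|s|^Ce^{-(\ell+1)|s|}\big).$$
*The admissible $\vartheta'$, the set $I'$ and the periods do not depend on $\beta$.*

*Proof.* Apply Proposition 4.3 and Lemma 5.1. Up to $O(e^{-(M-2)|s|})$, the form $\Xi[\mathfrak a_\vartheta]$ is the pull-back of $\Xi[\mathfrak a_{\vartheta'}]$ by $t\mapsto t^*+u$, plus $s$ times a finite combination of monomials $t^\alpha e^{-s\omega}$.

These monomials have order at least $2\rho-10\kappa$. For $g$, this follows from the order of $g-1$. For $g_0$ we have $P=0$. Moreover $Q=0$ at the ramification points, and $\mathfrak m$ has order at least $3\rho$ over the discs of the double points. Hence all periods that occur in degree at most $N$ in these monomials, or at most $N+1$ in $u$, satisfy $\operatorname{Re}(e^{i\vartheta'}\omega)\ge\rho$.

Now expand $\Xi[\mathfrak a_{\vartheta'}]$ in its Taylor series. Its coefficients of degree $j$ are $O(|s|^Ce^{10\kappa(j+1)|s|})$. Substitute $t^*+u$ and extract a coefficient of degree $i\le nN_0$. A term of degree $j$ contributes with at least $j-i$ factors from $u$, each of size $O(e^{-\rho|s|})$. So the terms with $j>i+N_0$ add up to $O(e^{-M|s|})$.

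The remaining terms that involve $u$ lie in $\sum e^{-s\omega}V_{\vartheta'}(n+1,I')$. The terms free of $u$ give the pull-back by $t\mapsto t^*$, which is invertible on jets of one-forms. ∎

## 6 Continuation in the Borel plane

### 6.1 Majors

Call $-\operatorname{Re}(e^{i\vartheta}\xi)$ the **depth** of $\xi$ in the direction $\vartheta$. For $\phi\in V_\vartheta(n,I)$, the *major*
$$\check\phi(\xi)=\int_{s_0}^{\infty e^{i\vartheta}}e^{s\xi}\phi(s)\,ds$$
is holomorphic where the depth is positive. It depends on $s_0$ only through an entire function.

**Lemma 6.1.** *Let $0\le n\le n_*$, and fix $I$ and $\vartheta$. There is a finite set $\Omega\subset\Pi$, independent of $\beta$, with the following property. For $\phi\in V_\vartheta(n,I)$, the major $\check\phi$ continues along every path in $\mathbb C\setminus\Omega$ whose initial depth $r>0$ and length $\lambda\le\ell$ satisfy*
$$\lambda<r+\ell-n\rho/2 .$$

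*Proof.* We use downward induction on $n$. If $\lambda<r$, the path stays at positive depth and there is nothing to prove. This settles $n=n_*$, and lets us assume $r\le\ell$.

Cover the circle of directions by finitely many intervals on which Lemma 5.2 and Proposition 5.3 hold for $(n,I)$. Choose a finite subdivision of the circle, containing $\vartheta$, such that any two neighbouring directions lie in one of these intervals. Take its mesh $\epsilon<\pi/4$ so small that $\ell(1-\cos\epsilon)\le\rho/2$.

Let $\vartheta_1,\vartheta_2$ be neighbours, both in the interval around $\vartheta_0$. Let $\xi$ have positive depth for both, and let $\phi_1\in V_{\vartheta_1}(n,I)$. Proposition 5.3 replaces $\phi_1$ by an element of $V_{\vartheta_0}(n,I)$. For that element we can turn the ray of integration from $\vartheta_1$ to $\vartheta_2$. Applying the proposition again, we get near $\xi$
$$\check\phi_1=\check\phi_2+\sum_\omega\check\psi_\omega(\,\cdot-\omega)+H,\qquad\phi_2\in V_{\vartheta_2}(n,I).\tag{6.1}$$
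The function $H$ is holomorphic within distance $\ell+1$ of $\xi$. Each $\psi_\omega$ lies in a module of level $n+1$ in the direction $\vartheta_1$ or $\vartheta_2$. In that direction, $\xi-\omega$ is deeper than $\xi$ by at least $\rho$.

Only finitely many periods and modules occur in these identities. Let $\Omega$ consist of $0$ and of the sets $\omega+\Omega'$, where $\Omega'$ is given by the induction hypothesis for the corresponding module.

Call the direction for which $e^{i\vartheta}\xi<0$ *ideal* for $\xi$. At the initial point, use (6.1) to turn towards the ideal direction until we are within $\epsilon$ of it. The depth increases during this process. Then follow the path, and switch to a neighbouring direction whenever the ideal direction reaches it. Since the path avoids $0$, there are finitely many switches. The term of level $n$ always stays at positive depth.

At a switch made after length $\lambda_0$, both depths are positive and at least $r-\lambda_0-\rho/2$. Each new term in (6.1) therefore starts at a depth $r'\ge r-\lambda_0+\rho/2$. The remaining length satisfies
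$$\lambda-\lambda_0<r'+\ell-(n+1)\rho/2 .$$
So this term continues along the rest of the path, by induction. The same is true of $H$. ∎

### 6.2 Proof of Theorem 2.1

Let $\phi\in V_\vartheta(0,I)$ be the $s$-component of $\Xi$ at $t=0$, and let $\hat\phi$ be the Borel transform of (5.2). By Lemma 5.2, $\hat\phi$ converges near $0$, and $\phi$ differs from a truncated Laplace integral of $\hat\phi$ by an exponentially small function. Hence, near $0$,
$$\check\phi(\xi)=-\hat\phi(\xi)\log\xi+\text{holomorphic}.$$
So $2\pi i\,\hat\phi$ is the difference of two determinations of $\check\phi$, related by an arbitrarily small loop. Lemma 6.1 with $n=0$ continues both of them. As $\ell$ is arbitrary, (5.2) is $\Pi$-resurgent.

Integration in $s$ divides a Borel transform by $-\xi$. Hence $\log(T/\theta)$ is $\Pi$-resurgent, with sets $\Omega_\ell$ independent of $\beta$.

We now use the theorem of Kamimoto and Sauzin [KaSa]. If a resurgent series without constant term is substituted into a convergent power series, the result is resurgent. Its singular sets can be chosen to depend only on the original ones, and to consist of finite sums of their elements. Therefore $T(\beta)$ is $\Pi$-resurgent for $\theta(\beta)\ne0$, again with sets independent of $\beta$.

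By the uniformity in Lemma 5.2, the Borel transform of $T$ is jointly holomorphic in $(\beta,\xi)$ near $\xi=0$, for $\theta(\beta)\ne0$. Hartogs' lemma, applied along a chain of discs, shows that its continuations are jointly holomorphic too.

Near a zero of $\theta$, choose a complex direction in which a small circle avoids the theta divisor. The coefficients of $T$ are entire, so $T(\beta)$ is the mean of $T$ over such a circle centred at $\beta$. The continuations therefore exist, and are holomorphic, for all $\beta$.

We may now integrate in (3.1), and we find that $e^F$ is $\Pi$-resurgent. A last application of [KaSa], to the logarithm, gives the result for $F$. ∎

## 7 Conclusion

We have shown that the all-genus free energy of topological recursion is resurgent, and that all its Borel singularities, on all sheets, lie at periods of $y\,dx$. The result covers Strebel graphs, minimal models and toric Calabi–Yau threefolds. The proof also shows that the Stokes phenomenon has only two sources: twists of the line bundle along cycles, and couplings between the two branches at a double point.

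Two questions are not settled here. The first is to identify the shifts $u$ of Proposition 4.3 with BPS invariants, as predicted in [GM, IM]. The second is to bound the Borel transform at infinity, which would require controlling the size of the networks as $M$ grows.

## Appendix A Choice of the discs

Over a compact subset of $\mathcal C$ there are finitely many special values and, locally, finitely many differences modulo $\Lambda_y$. They are continuous, so (I)–(IV) follow from (H1) and (H2) when the radii are small.

Outside that compact set, (H3) and Gronwall's inequality show that $|p|+|p'|$ varies by a bounded factor on discs of fixed radius. The zeros of $p$ are simple, with $|p'|\ge1/C$ and $p''/p'$ bounded near them. This gives (II) with $k=2$, uniformly.

If $|p/p'|$ is very small at a point, Rouché's theorem gives a zero of $p$ nearby. So, at a fixed distance from the zeros of $p$, we have $|p|\ge c$ and $|p'/p|$ is bounded. This gives (I), first for the special discs and then for the ordinary ones.

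## Appendix B Verification of the examples

**Strebel graphs.** We have $y'(0)=1-uI_1(u)/2I_0(u)\ne0$ for $\mu<\mu_c$ [CED], which is (H1). The nonzero differences are $\pm2y$.

Let $\mathcal I(v)=I_0(L\sqrt v)$ and $r=\sqrt x$. Comparing power series gives
$$y=z-\mu\int_0^z\mathcal I'(x-v^2)\,dv,\qquad\int_0^r\mathcal I'(r^2-v^2)\,dv=\frac{\cosh Lr-1}{2r}.$$
Put $C_r=\mu\cosh(Lr)/2r^2$ and $S_r=\mu\sinh(Lr)/2r^2$. For large $z\sim r$ we get $y=r(1-C_r)+O(1/r)$, with a remainder holomorphic in $1/r$. Hence
$$\frac{dy}{dx}=-\frac L2S_r+O\Big(\frac{1+|C_r|}{|r|}\Big),\qquad\frac{d^2y}{dx^2}=O\Big(\frac{1+|C_r|}{|r|}\Big).$$
If $|1-C_r|\ge\frac12$, then $|y|\ge c|r|(1+|C_r|)$. Otherwise $|S_r|\ge\frac13$, because $C_r^2-S_r^2\to0$. This proves (H3). By appendix A the zeros of $y$ are then uniformly separated in $x$, which gives (H2).

**Minimal models.** For coprime $p$ and $q$, the polynomials $T_p'$ and $T_q'$ have simple zeros and no common zero. The singularities of $T_p(x)=T_q(y)$ are finitely many nodes, with branches transverse to both axes. At infinity the nonzero differences behave like nonzero multiples of $x^{p/q}$.

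**Mirror curves.** Smoothness gives (H1) and (H2). At a puncture, each determination has the form
$$y=\lambda x+\mathrm{const}+O(e^{-c|\operatorname{Re}x|}),$$
where the slope $\lambda$ is given by a side of the Newton polygon. For a given side, transversality shows that distinct determinations have distinct constants, and these constants are uniformly separated. So $p''$ is bounded, and either $p'$ or $p$ is bounded away from zero. This is (H3).
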